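\documentclass[12pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\bP}{\mathbb P}
\newcommand{\bE}{\mathbb E}
\newcommand{\hP}{\widehat{\mathbb P}}
\newcommand{\hE}{\widehat{\mathbb E}}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\newcommand{\osc}{\operatorname{osc}}
\newcommand{\dist}{\operatorname{dist}}

\title{Displacement Exponents for Brownian Motion among Mobile Traps via Gaussian Domination}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent We find the displacement exponents of a Brownian particle conditioned to avoid a Poisson system of Brownian traps until time $T$, in dimensions $1$, $3$ and $d\ge5$. On the line the path has width $T^{1/3}$ and its endpoint has size $T^{1/4}$, both up to a logarithm. This confirms predictions of \cite{ABB05,ADS17} and improves the upper bound $T^{5/11}$ of \cite{Oz19}. In three dimensions the endpoint has exact order $T^{1/4}$, while for $d\geq5$ it has order $T^{1/2}$. The proofs adapt the confinement and domination method developed in \cite{Sel22} for the polaron.
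\end{abstract}

\section{Introduction}

The trapping reaction $A+B\to B$ is a basic model of diffusion-limited kinetics. A particle diffuses through a cloud of traps, which also diffuse, and is destroyed on contact. Survival for a long time is a rare event. In this paper we ask how far a surviving particle travels.

Fix a dimension $d$, a diffusivity $\kappa>0$, a density $\nu>0$ and a time horizon $T$. Let $\bP$ be the law of a Brownian motion $X$ in $\R^d$ with $X_0=0$ and covariance $\kappa tI$. The traps form a Poisson process on $C([0,T];\R^d)$ of intensity $\nu\Lambda$, where $\Lambda$ is the law of standard Brownian motion started from Lebesgue measure. A trap $Y$ \emph{hits} $X$ if $|Y_u-X_u|\le1$ for some $u\le T$. (By scaling, the unit radius and unit trap diffusivity lose no generality.) Given that no trap hits it, the particle has law
\begin{equation}\label{eq:model}
 d\hP(X)=\frac{e^{-\nu F(X)}}{Z_T}\,d\bP(X),\qquad F(X)=\Lambda(Y\text{ hits }X).
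\end{equation}
Thus $F(X)$ is the expected volume of a Wiener sausage with drift $X$.

The survival probability $Z_T$ is well understood. The order of $-\log Z_T$ is $\sqrt T$, $T/\log T$ and $T$ for $d=1$, $d=2$ and $d\geq3$ respectively; see \cite{BB02,DGRS12,PSSS13} for continuum and lattice versions. A key input is the Pascal principle, that $F$ is minimized by constant paths \cite{MOBC03,PS12}.

Much less is known about the path. For immobile traps there is a detailed theory \cite{Szn98}. For mobile traps on the line, a perturbative calculation in \cite{ABB05} predicted the exponent $1/4$ for the endpoint, and $1/3$ for paths returning to their starting point. Athreya, Drewitz and Sun \cite{ADS17} proved that the maximal displacement of the lattice model lies between $T^{1/3}$ and $T^{11/24+\eps}$, and conjectured that $1/3$ is correct. \"Oz \cite{Oz19} treated \eqref{eq:model} and lowered the upper bound to $T^{5/11}$. The behavior for $d\ge2$ is posed as an open problem in \cite{ADS19}. The only result there that we know of is an invariance principle for the lattice model with $d\ge6$ and weak killing \cite{ADS25}.

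Our results hold for all $\kappa,\nu>0$ and $T\ge2$. The constants $c,C>0$ depend only on $d,\kappa,\nu$.

\begin{theorem}\label{thm:one}
Let $d=1$. Then $\hE[X_t^2]\le C(tT)^{1/3}$ for all $t\le T$, and
\[
 cT^{1/3}\le \hE\Big[\max_{t\le T}|X_t|\Big]\le CT^{1/3}\log T,\qquad
 cT^{1/4}\le \hE|X_T|\le CT^{1/4}\log T .
\]
\end{theorem}

\begin{theorem}\label{thm:three}
Let $d=3$. For all $0\le s<t\le T$, $K\ge1$ and $\eps>0$,
\[
 \hP\big[|X_t-X_s|\ge K(t-s)^{1/4}\big]\le CK^{-c},\qquad
 \hP\big[|X_T|\le\eps T^{1/4}\big]\le C\sqrt\eps .
\]
\end{theorem}

\begin{theorem}\label{thm:high}
In every dimension $\hE|X_T|^2\le d\kappa T$. Moreover $\hE|X_T|^2\ge cT$ if $d\ge5$, and $\hE|X_T|^2\ge cT/\log T$ if $d=4$.
\end{theorem}

So the survivor is subdiffusive in three dimensions, although the traps are transient and however dilute they are.

The starting point is that $\hP$ is self-attractive, since a path which returns to where it has been finds the traps already depleted. In this respect it resembles the path measure of the Fr\"ohlich polaron. Sellke \cite{Sel22} analyzed that measure by the following scheme. A correlation inequality first dominates it by Brownian motion, which gives some confinement. On the confinement event the interaction contains an explicit quadratic stiffness, and the correlation inequality allows the rest of the interaction to be discarded. The resulting comparison measure is more confined, and this gain is fed back. Finally, time averages of the path are shown to move more slowly than single values.

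We follow this scheme. On the line $F$ is even and convex, so the Gaussian correlation inequality applies as in \cite{Sel22}. The stiffness, which is not visible in \eqref{eq:model}, comes from traps that make their closest approach at two separate times. For $d\ge2$ convexity is lost. There we find a substitute: conditionally on the path folded across any hyperplane, the signs of its excursions form a ferromagnet. Griffiths' inequalities then do the work of the Gaussian correlation inequality. Related uses of reflections appear in the cluster algorithms of \cite{DK95,CAP20} and in the proof of the Pascal principle in \cite{PS12}. Griffiths' inequalities were applied to self-repelling walks in \cite{SS26}.

\begin{remark}
We treat only Brownian motions and hard traps, not the lattice model. For $d=2$ we obtain only the diffusive upper bound, and for $d=4$ a logarithmic gap remains. We do not identify the logarithmic corrections in Theorem~\ref{thm:one}.
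\end{remark}

\section{Preliminaries}

\subsection{Basic Notation}

We write $\|\cdot\|_p$ for the $L^p(\hP)$ norm and $\osc_JX$ for the diameter of $X(J)$. The two halves of an interval $J$ are $J^-$ and $J^+$, and
\[
 \overline X_J=\frac1{|J|}\int_JX_u\,du,\qquad \Delta_J(X)=\overline X_{J^+}-\overline X_{J^-}.
\]
The dyadic subintervals of $J$ are those obtained by repeated halving. The measure $\Lambda$ is invariant under isometries of $\R^d$ and under time reversal. Hence so is $F$, and $\hP$ is invariant under orthogonal maps and under $X\mapsto X_{T-\cdot}-X_T$.

\subsection{Correlation Inequalities}

We use the Gaussian correlation inequality of \cite{Roy14} in the following form, which follows by integrating over level sets.

\begin{theorem}\label{thm:gci}
Let $\gamma$ be a centered Gaussian measure on a finite-dimensional space. Let $g\ge0$ be even with convex superlevel sets and $\int g\,d\gamma=1$. Then $\int_Bg\,d\gamma\ge\gamma(B)$ for every symmetric convex set $B$.
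\end{theorem}

Next consider countably many independent uniform signs $\sigma_e$, reweighted by
\begin{equation}\label{eq:ferro}
 \exp\Big(\sum_A\beta_A\prod_{e\in A}\sigma_e\Big),\qquad \beta_A\ge0,\quad\sum_A\beta_A<\infty,
\end{equation}
where $A$ ranges over finite sets. We call this a \emph{ferromagnet} and write $\langle\cdot\rangle$ for its expectation.

\begin{theorem}\label{thm:griffiths}
In a ferromagnet, $\langle\sigma_e\sigma_{e'}\rangle$ is non-negative and non-decreasing in each $\beta_A$. Suppose the weight is $\exp(\sum_i\beta_i\one\{\sigma_{e_i}=\sigma_{e_i'}\})$ for finitely many edges $e_ie_i'$. Then $\langle\sigma_e\sigma_{e'}\rangle$ is at least the probability that $e$ and $e'$ are connected when the edges are open independently with probabilities $1-e^{-\beta_i/2}$.
\end{theorem}

The first part is Griffiths' inequalities \cite{Gin70}, extended to countably many signs by a limit. The second follows from the random-cluster representation and its comparison with independent percolation \cite[Chapters 1 and 3]{Gri06}, which give the larger probabilities $\tanh(\beta_i/2)$.

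We also use Borell's lemma \cite{Bor74}: a real log-concave variable $\xi$ with $\Pr(|\xi|\le x)\ge2/3$ has $L^p$ norm at most $Cpx$ for $p\geq1$. In particular its $L^p$ norm is at most $Cp$ times its $L^2$ norm.

\subsection{Proof Outline}

Section~\ref{sec:signs} proves that the increments of $X$ are sub-Gaussian in every dimension. This is the initial confinement.

For $d=1$, suppose all increments have variance at most $m$. Section~\ref{sec:onestep} shows that $F$ is then uniformly convex in coarse directions, on a symmetric convex event of large probability. Gaussian domination turns this into the bound
\[
 \hE[\Delta_J^2]\le(\eps m^{3/2}+C_\eps T)/\sqrt{|J|}.
\]
Summing over dyadic scales in Section~\ref{sec:iterate} gives $m^{3/2}\le C(\eps m^{3/2}+C_\eps T)$ for the best $m$, and hence $m\le CT^{2/3}$. Near the ends of $[0,T]$ the stiffness is larger, which explains the smaller exponent of the endpoint.

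For $d=3$ we fold the path across a plane at a random height. At most times the path is then at distance at least $a$ from the plane. Consider the traps which touch the folded path in both halves of a time interval of length $L\ge a^2$, without meeting the plane in between. Their mass is roughly $a^2/\sqrt L$, and each of them couples two signs. When $a\gg T^{1/4}$ these couplings are strong on every scale, so most of the path lies on one side of the plane. This is carried out in Section~\ref{sec:three}. The lower bounds are proved in Section~\ref{sec:lower}.

\section{Sign Decomposition of the Path Measure}\label{sec:signs}

Fix a time $o\in[0,T]$ and a level $z\ne0$, and set $Z=X-X_o-ze_1$. For $x\in\R^d$ let $x^*=(|x^1|,x^2,\dots,x^d)$. An \emph{excursion} of a path is a connected component of the set of times at which its first coordinate is nonzero. Let $\sigma_e$ be the sign of $Z^1$ on the excursion $e$, and write $\sigma_u$ for its sign at time $u$.

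Under $\bP$, given $Z^*$, the signs are independent and uniform except that $\sigma_o=-\operatorname{sgn}z$. Likewise, under $\Lambda$ the signs of all excursions of $Y$ are independent and uniform given $Y^*$. We call $u$ a \emph{contact time} if $|Y_u^*-Z_u^*|\le1$.

\begin{lemma}\label{lem:ferro}
Given $Z^*$, the weight $e^{-\nu F(X)}$ is proportional to one of the form \eqref{eq:ferro} in which every $|A|$ is even. Consequently $\hE[\sigma_u\sigma_v\mid Z^*]=\langle\sigma_u\sigma_v\rangle$ for this ferromagnet.
\end{lemma}

\begin{proof}
We have $F(X)=F(Z)$. A trap with no contact time does not hit $Z$. The set $\mathcal C$ of traps with a contact time does not depend on the signs, and $\Lambda(\mathcal C)\le 2F(Z^*)<\infty$. Therefore
\begin{equation}\label{eq:avoid}
 -F(Z)=-\Lambda(\mathcal C)+\int_{\mathcal C}p(Y^*,\sigma)\,d\Lambda(Y),
\end{equation}
where $p(Y^*,\sigma)$ is the conditional probability, given $Y^*$, that $Y$ does not hit $Z$.

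The mirror image of $Y_u^*$ is at least as far from $Z_u^*$ as $Y^*_u$ is. If the mirror image ever comes within distance $1$ of $Z_u^*$, then $p=0$ for all $\sigma$. Otherwise both first coordinates are nonzero on the compact set of contact times, which thus meets finitely many excursions of each path. The trap then avoids $Z$ exactly when the two paths have opposite signs at every contact time. For an excursion $f$ of $Y$, let $E_f$ be the set of excursions of $Z$ that share a contact time with $f$. Then
\begin{equation}\label{eq:p}
 p(Y^*,\sigma)=\prod_{f:E_f\ne\emptyset}\tfrac12\,\one\{\sigma\text{ is constant on }E_f\}.
\end{equation}
Each indicator is a product of factors $(1+\sigma_e\sigma_{e'})/2$. So $p$ is a combination of even products of signs, with non-negative coefficients summing to at most $1$. Integrating proves the first claim. The weight is invariant under a global flip, so conditioning on $\sigma_o$ does not change pair correlations.
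\end{proof}

\begin{proposition}\label{prop:dom}
For $s<t$ and $\theta\in\R$ we have $\hE\,e^{\theta(X_t^1-X_s^1)}\le e^{\kappa\theta^2(t-s)/2}$. Consequently, for every interval $J\subseteq[0,T]$ and $p\ge1$,
\begin{equation}\label{eq:osc}
 \hE(X_t^1-X_s^1)^2\le\kappa(t-s),\qquad \|\osc_JX\|_p\le C\sqrt{p|J|}.
\end{equation}
\end{proposition}

\begin{proof}
Fix $r>0$. Let $\tau_0=s$, and let $\tau_{i+1}$ be the first time after $\tau_i$ at which $X^1$ is at distance $r$ from $X^1_{\tau_i}$. Put $S_i=X^1_{\tau_i}-X^1_s$ and $N=\max\{i:\tau_i\le t\}$.

Take $o=s$ and $z\in r\mathbb Z\setminus\{0\}$. The times $\tau_i$ are determined by $Z^*$, and so is the event $\{S_i=z,N=n\}$ for $i<n$. On this event
\[
 (S_{i+1}-S_i)\operatorname{sgn}z=-r\sigma_o\sigma_{\tau_{i+1}},
\]
which has non-positive conditional mean by Lemma~\ref{lem:ferro} and Theorem~\ref{thm:griffiths}. Now
\[
 \cosh\theta S_{i+1}=\cosh\theta r\,\cosh\theta S_i+\frac{S_{i+1}-S_i}{r}\,\sinh\theta r\,\sinh\theta S_i .
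\]
Summing over $z$, the last term has non-positive expectation on $\{N=n\}$. Induction on $i$ and summation over $n$ give $\hE[\cosh(\theta S_N)(\cosh\theta r)^{-N}]\le1$.

As $r\to0$, we have $S_N\to X_t^1-X_s^1$ and $r^2N\to\kappa(t-s)$ in probability under $\bP$, hence under $\hP$. Fatou's lemma and symmetry prove the first claim. The bounds \eqref{eq:osc} follow by expanding at $\theta=0$ and by the usual chaining for sub-Gaussian processes.
\end{proof}

\section{A One-Step Estimate on the Line}\label{sec:onestep}

In this section and the next $d=1$, and $Y$ is a standard Brownian motion started at $0$, with law $\Pr$. The sausage is an interval, so
\begin{equation}\label{eq:range}
 F(X)=2+M(X)+M(-X),\qquad M(X)=\bE^Y\Big[\max_{u\le T}(X_u+Y_u)\Big].
\end{equation}
In particular $F$ is even, convex and $2$-Lipschitz in the uniform norm. Define
\[
 D^2F(X)[h]=\liminf_{t\downarrow0}\,t^{-2}\big(F(X+th)+F(X-th)-2F(X)\big)\ge0 .
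\]
The next lemma converts convexity on a confinement event into a variance bound.

\begin{lemma}\label{lem:confined}
Every continuous linear functional $\ell$ on $C([0,T])$ has a log-concave law under $\hP$. Let $N$ be a continuous seminorm with $\hE N\le1$. Suppose that
\[
 \ell(h)^2\le v\Big(\kappa^{-1}\int_0^T\dot h^2+\nu D^2F(X)[h]\Big)
\]
whenever $N(X)\le5$ and $h$ is Lipschitz. Then $\hE[\ell^2]\le C_0v$ for an absolute constant $C_0$.
\end{lemma}

\begin{proof}
Restrict to paths that start at $0$ and are linear between multiples of $T/n$. Let $\hP_n$ have density proportional to $e^{-U}$ on this space, where $U=\frac1{2\kappa}\int\dot X^2+\nu F$. Then $\hP_n$ is log-concave, and $\hP_n\to\hP$ weakly because $e^{-\nu F}$ is bounded and continuous. This gives the first claim. Also the symmetric convex set $\mathcal K=\{N\le5\}$ has $\hP_n(\mathcal K)\ge3/4$ for large $n$.

Put $Q=\frac1{4\kappa}\int\dot X^2+\frac{\ell^2}{4v}$. By hypothesis, $U-Q$ has non-negative lower symmetric second derivative along every segment in $\mathcal K$. Since it is continuous, it is convex on $\mathcal K$. Thus $\hP_n(\cdot\mid\mathcal K)$ has an even log-concave density with respect to the Gaussian measure $\gamma\propto e^{-Q}$. Under $\gamma$, the variance of $\ell$ is at most $2v$. Theorem~\ref{thm:gci} gives
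\[
 \hP_n\big[|\ell|\le3\sqrt{2v}\big]\ge\tfrac34\cdot\tfrac89=\tfrac23 .
\]
Apply Borell's lemma and let $n\to\infty$.
\end{proof}

Because the density here is log-concave, the inequalities of \cite{BL76} could also be used in this step.

The convexity of $M$ comes from near ties for the maximum. For a fixed continuous path $X$, put $W=X+Y$ and $W_I=\max_IW$. Let $E_{I,I'}$ be the event that $\min(W_I,W_{I'})>W_u$ for all $u\notin I\cup I'$.

\begin{lemma}\label{lem:ties}
Let $J\subseteq[0,S]\subseteq[0,T]$ be an interval of length $L$. Let $I,I'\subseteq J$ be closed intervals of length $\delta$ at distance at least $\delta$. Suppose that for some $A\ge1$ and $x_0\in\R$,
\begin{equation}\label{eq:wall}
 |X_u-x_0|\le A\sqrt\delta\,\big(1+\dist(u,J)/\delta\big)^{1/3}\qquad\text{for all }u\in[0,T].
\end{equation}
Then for $0<r\le\sqrt\delta$, with $c_A>0$ depending only on $A$,
\[
 \Pr\big[E_{I,I'},\ |W_I-W_{I'}|\le r\big]\ge\frac{c_A\,r\,\delta^2}{L^{3/2}\sqrt{ST}} .
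\]
\end{lemma}

We prove this in the next subsection, and first deduce the main estimate.

\begin{proposition}\label{prop:step}
For each $\eps>0$ there is $C_\eps$ with the following property. Suppose $S\le T$ and $m>0$ satisfy
\begin{equation}\label{eq:hyp}
 \hE(X_t-X_s)^2\le m\max(1,t/S)^{1/3}\qquad\text{for all }0\le s\le t\le T.
\end{equation}
Then every interval $J\subseteq[0,S]$ of length $L$ satisfies
\[
 \hE[\Delta_J^2]\le\frac{\eps m^{3/2}+C_\eps\sqrt{ST}}{\sqrt L}.
\]
\end{proposition}

\begin{proof}
By \eqref{eq:osc} we have $\hE[\Delta_J^2]\le\kappa L$, so we may assume $L\ge c_\eps m$.

\emph{Confinement.} Let $t_0$ be the left endpoint of $J$, put $w=m^{3/8}L^{1/8}$, and define
\[
 N_0(X)=\sup_{u\le T}\frac{|X_u-X_{t_0}|}{w\,(1+|u-t_0|/L)^{1/3}}.
\]
For $j\ge0$, the times within $2^jL$ of $t_0$ lie in $[0,2^{j+1}S]$. They are covered by at most $C_\eps2^jL/m$ intervals of length at most $m$. By \eqref{eq:hyp}, Borell's lemma and \eqref{eq:osc}, the maximum of $|X_u-X_{t_0}|$ over one such interval has $L^8$ norm at most $C\sqrt m\,2^{j/6}$. The maximum over all of them therefore has $L^8$ norm at most
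\[
 C_\eps\sqrt m\,2^{j/6}(2^jL/m)^{1/8}=C_\eps w\,2^{7j/24}.
\]
Since $7/24<1/3$, summing over $j$ gives $\hE N_0\le C_\eps$. Set $N=N_0/C_\eps$.

Define $\eta$ by $24C_0\kappa\eta^2=\eps$, and let $n=\lceil L/(4\eta w^2)\rceil$ and $\delta=L/4n$. Then
\[
 \min(L/4,\eta w^2/2)\le\delta\le\eta w^2 .
\]
As $w^2=L(m/L)^{3/4}\le C_\eps L$, we have $w^2\le C_\eps\delta$. Hence every $X$ with $N(X)\le5$ satisfies \eqref{eq:wall} with $x_0=X_{t_0}$ and some $A=A_\eps$.

\emph{Convexity.} Fix such an $X$ and a Lipschitz $h$. Cut $J$ into $2n$ blocks of length $2\delta$, and mark the closed left half of each block. Below, $I$ and $I'$ range over the marked intervals in blocks of $J^-$ and $J^+$ respectively. Put $g_{II'}=\min\{|h_u-h_{u'}|:u\in I,u'\in I'\}$.

The second difference $\max(W+th)+\max(W-th)-2\max W$ is always non-negative. On $E_{I,I'}$ it is at least $tg_{II'}-|W_I-W_{I'}|$, as we see by evaluating the first two maxima at the maximizers of $W$ in $I$ and $I'$, in the better order. The events $E_{I,I'}$ are pairwise disjoint. Taking expectations, for small $t>0$ we get
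\[
 M(X+th)+M(X-th)-2M(X)\ge\sum_{I,I'}\int_0^{tg_{II'}}\Pr\big[E_{I,I'},\ |W_I-W_{I'}|\le r\big]\,dr .
\]
Since $M(-X)$ is convex too, Lemma~\ref{lem:ties} yields
\[
 D^2F(X)[h]\ge\frac{c_\eps\delta^2}{L^{3/2}\sqrt{ST}}\sum_{I,I'}g_{II'}^2 .
\]

\emph{Domination.} The number $\Delta_J(h)$ is the mean of $n^2$ differences of block averages. Each difference is at most $g_{II'}$ plus the oscillations of $h$ on the two blocks. The squared oscillation on a block is at most $2\delta$ times the integral of $\dot h^2$ over it. Hence
\[
 \Delta_J(h)^2\le\frac3{n^2}\sum_{I,I'}g_{II'}^2+\frac{6\delta}n\int_J\dot h^2
 \le C_\eps\sqrt{\frac{ST}L}\,D^2F(X)[h]+\frac{24\delta^2}L\int_0^T\dot h^2 .
\]
Finally $\delta^2/L\le\eta^2m^{3/2}/\sqrt L$, so Lemma~\ref{lem:confined} completes the proof.
\end{proof}

\subsection{Proof of Lemma~\ref{lem:ties}}

By scaling and translation assume $\delta=1$ and $x_0=0$. Write $I=[a,a+1]$ and $I'=[b,b+1]$ with $a<b$, so that $D=b-a-1\in[1,L]$.

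We first claim that for $x=x(A)\ge A+3$ large enough and all $t\geq0$,
\begin{equation}\label{eq:bessel}
 \Pr\big[x-1+Y_v>A(1+v)^{1/3}\text{ for all }v\le t\big]\ge c_A(1+t)^{-1/2}.
\end{equation}
Let $R$ be a three-dimensional Bessel process started at $x-1$. By Doob's transform, the left side is the expectation of $(x-1)/R_t$ on the event that $R$ stays above the same curve until time $t$. A Bessel process from $0$ eventually stays above this curve, by the Dvoretzky--Erd\H os test, and it can be coupled to lie below $R$. So for large $x$, with probability at least $3/4$ the process $R$ stays above the curve forever. Also $R_t\le4(x+\sqrt{3t})$ with probability at least $3/4$. This proves \eqref{eq:bessel}.

Now require that on each of $I$ and $I'$, the increment of $Y$ from the left endpoint stays within $1$ of the tent function of height $2x$. This has probability at least $c_A$. Since $|X|\le A$ on $J$, it forces
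\[
 W_I-Y_a,\quad W_I-Y_{a+1},\quad W_{I'}-Y_b,\quad W_{I'}-Y_{b+1}\ \in[x,3x].
\]
Condition on the increments in $I$ and $I'$, which determine these four numbers. The increments on the three remaining intervals are independent.

By \eqref{eq:bessel}, applied backwards from $a$, we have $W<W_I-1$ on $[0,a]$ with probability at least $c_A/\sqrt S$. Similarly $W<W_{I'}-1$ on $[b+1,T]$ with probability at least $c_A/\sqrt T$.

On $[a+1,b]$ consider the Brownian motion $V=W_I-1-A-Y$. It starts in $[2,3x]$, and if it stays positive then $W<W_I-1$ on this interval. Moreover $|W_I-W_{I'}|\le r$ exactly when $V_b$ is within $r$ of the given number $W_{I'}-Y_b-1-A\in[2,3x]$. The transition density of Brownian motion killed at $0$ is
\begin{equation}\label{eq:killed}
 (2\pi D)^{-1/2}e^{-(y-y')^2/2D}\big(1-e^{-2yy'/D}\big),
\end{equation}
which is at least $c_AD^{-3/2}$ for $y,y'\in[1,3x+1]$. So both requirements hold with probability at least $c_ArL^{-3/2}$.

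Since $r\le1$, these events together imply $E_{I,I'}$. Multiplying their probabilities proves the lemma. \qed

\section{Feeding Back the Improved Confinement}\label{sec:iterate}

\begin{proof}[Proof of the upper bounds in Theorem~\ref{thm:one}]
Let $\rho$ be the smallest number such that $\hE(X_t-X_s)^2\le\rho\,t^{1/3}$ for all $0\le s\le t\le T$. It is finite by \eqref{eq:osc}. For every $S\le T$, hypothesis \eqref{eq:hyp} holds with $m=\rho S^{1/3}$. Thus each $J\subseteq[0,S]$ satisfies
\begin{equation}\label{eq:haar}
 \hE[\Delta_J^2]\le\min\big(\kappa|J|,\ B/\sqrt{|J|}\big),\qquad B=\sqrt S\,\big(\eps\rho^{3/2}+C_\eps\sqrt T\big).
\end{equation}
For $t\le S$, choose nested dyadic subintervals $J_0=[0,S]\supset J_1\supset\cdots$ containing $t$. Then $X_t-\overline X_{[0,S]}=\sum_k\pm\frac12\Delta_{J_k}$. Summing the two geometric series in \eqref{eq:haar} gives
\[
 \|X_t-\overline X_{[0,S]}\|_2\le CB^{1/3},
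\]
with $C$ independent of $\eps$. So $\hE(X_S-X_s)^2\le CB^{2/3}$ for all $s\le S\le T$. By the minimality of $\rho$,
\[
 \rho^{3/2}\le C\big(\eps\rho^{3/2}+C_\eps\sqrt T\big).
\]
Taking $\eps=1/2C$ shows $\rho\le CT^{1/3}$, which is the first assertion.

For the maximum, cover $[0,T]$ by $\lceil T^{1/3}\rceil$ intervals of length at most $T^{2/3}$. By Borell's lemma and \eqref{eq:osc}, the maximum of $|X|$ on each has $L^p$ norm at most $CpT^{1/3}$. Taking $p=1+\log T$ gives $\hE\max|X|\le CT^{1/3}\log T$.

For the endpoint, \eqref{eq:haar} with $J=[0,S]$ now reads $\hE[\Delta_{[0,S]}^2]\le C\min(S,\sqrt T)$. Summing square roots over $S=2^{-k}T$ gives $\|\overline X_{[0,T]}-X_0\|_2\le CT^{1/4}\log T$. By time reversal the same bound holds for $\overline X_{[0,T]}-X_T$.
\end{proof}

\section{Slow Motion in Three Dimensions}\label{sec:three}

Throughout this section $d=3$. We first compare the positions at two random times.

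\begin{proposition}\label{prop:typical}
Let $J\subseteq[0,T]$ be an interval of length $\ell$, and let $U,V$ be independent uniform points of $J$, independent of $X$. Then $\hP[|X_U-X_V|\ge K\ell^{1/4}]\le CK^{-c}$ for all $K\ge1$.
\end{proposition}

We may assume that $K$ exceeds a large constant. We may also assume $K\le\sqrt\ell$, since otherwise \eqref{eq:osc} bounds the probability by $C/K$. Put $R=K\ell^{1/4}$. Choose lengths $L_0$ and $\delta$ of the form $2^{-k}\ell$ with
\[
 \tfrac12K\sqrt\ell<L_0\le K\sqrt\ell,\qquad \tfrac12K^{1/4}<\delta\le K^{1/4},
\]
and set $a=\sqrt{L_0}$. Note that $a^2\ge K^2/2$ is much larger than $\delta$.

Fix $o\in J$, take the level $z$ uniform in $[R,2R]$ and independent of $X$, and define $Z$ as in Section~\ref{sec:signs}. Until the end of Lemma~\ref{lem:cluster}, probabilities include the average over $z$.

\subsection{Good Cells and Their Couplings}

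The dyadic subintervals of $J$ of length $L_0$ are \emph{base intervals}. Those of length $\delta$ are \emph{cells}, and we identify a cell with its midpoint. A cell $u$ is \emph{good} if:
\begin{enumerate}
\item[(i)] $|Z^1|\ge a$ throughout the base interval containing $u$;
\item[(ii)] for each integer $j\ge\delta/4$, the oscillation of $Z^*$ is at most $j^{1/10}$ on each of the windows $[u+j,u+j+1]$ and $[u-j-1,u-j]$, intersected with $[0,T]$.
\end{enumerate}
If (i) fails, then either $|Z_u^1|\le2K^{1/4}a$, or $X$ oscillates by more than $K^{1/4}a$ on the base interval. The former has probability at most $4K^{1/4}a/R\le4K^{-1/4}$, because $z$ is uniform. The latter has probability at most $CK^{-1/2}$ by \eqref{eq:osc}. Folding does not increase distances, so \eqref{eq:osc} with $p=20$ shows that (ii) fails with probability at most $C/\delta$. Thus
\begin{equation}\label{eq:good}
 \hP[u\text{ is not good}]\le CK^{-1/4}.
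\end{equation}

Let $J'$ be a dyadic subinterval of $J$ of length $L\ge2L_0$, and put
\[
 b=K\ell/L\ge K,\qquad \lambda^2=\tfrac18\log b\ge1 .
\]
Cells $u<v$ in opposite halves of $J'$ form a \emph{close pair of scale $L$} if
\[
 v-u\ge\lambda^2\qquad\text{and}\qquad|Z_u^*-Z_v^*|\le\lambda\sqrt{v-u}.
\]
Goodness and closeness depend only on $Z^*$. For a close pair of good cells, let $\mathcal C_{uv}$ be the set of traps such that
\begin{itemize}
\item $u$ and $v$ are contact times, and there are no contact times outside these two cells;
\item $Y^1$ does not vanish on $[u-\delta/2,v+\delta/2]$.
\end{itemize}
These sets are determined by $Y^*$ and are disjoint for distinct pairs. By (i) and \eqref{eq:p}, a trap in $\mathcal C_{uv}$ has
\begin{equation}\label{eq:pair}
 p(Y^*,\sigma)=\tfrac12\one\{\sigma_u=\sigma_v\}.
\end{equation}

\begin{lemma}\label{lem:coupling}
A close pair of scale $L$ of good cells satisfies $\frac\nu2\Lambda(\mathcal C_{uv})\ge\beta_L:=c\,a^2L^{-5/2}e^{-\lambda^2}$.
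\end{lemma}

\begin{proof}
Let $D=v-u\in[\lambda^2,L]$. Consider the traps with $Y^1>0$ on $[u,v]$ whose positions $y=Y_u$ and $y'=Y_v$ lie within distance $1$ of $Z_u^*$ and $Z_v^*$. Then $y^1,y'^1\ge a/2$ and $|y-y'|^2/2D\le\lambda^2+4$. By \eqref{eq:killed}, the mass of these traps is at least
\[
 cD^{-3/2}e^{-\lambda^2}\big(1-e^{-a^2/2D}\big)\ge c\,a^2L^{-5/2}e^{-\lambda^2}.
\]
It suffices to show that, given $y$ and $y'$, such a trap belongs to $\mathcal C_{uv}$ with probability at least $1/2$.

Before $u$ and after $v$ the trap is a free Brownian motion. So $Y^1$ vanishes on one of the two outer half-cells with probability at most $C\delta/a^2$.

On $[u,v]$ the coordinates are independent. The last two are Brownian bridges and the first is a three-dimensional Bessel bridge. The latter is the norm of a Brownian bridge in $\R^3$ from $\zeta_0=(y^1,0,0)$ to a random point $\zeta$, which has density proportional to $e^{-|\zeta-\zeta_0|^2/2D}$ on the sphere of radius $y'^1$. In polar coordinates one sees that $(|\zeta-\zeta_0|^2-|y^1-y'^1|^2)/2D$ is a truncated standard exponential variable. Also $|y-y'|\le3D$. We obtain two facts, valid on the free parts as well.
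\begin{itemize}
\item The oscillation of $Y$ on a time interval of length $1$ has bounded moments of every order.
\item At a time whose distance from $\{u,v\}$ is $j$, the density of $Y^*$ is at most $Cj^{-3/2}$.
\end{itemize}
For the second fact, the Brownian bridges have variance at least $j/2$ at that time, and the norm of a Gaussian vector in $\R^3$ with covariance $s^2I$ and any mean has density at most $C/s$.

Every time outside the two cells lies in a window from (ii) attached to the nearer of $u$ and $v$, with some index $j\ge\delta/4$. Suppose this window contains a contact time. Then either $Y$ oscillates by more than $j^{1/10}$ on it, or $|Y^*-Z^*|\le3j^{1/10}$ at its endpoint at distance $j$ from $\{u,v\}$. The probability is at most $Cj^{-2}+Cj^{3/10-3/2}$. The sum over all windows is at most $C\delta^{-1/5}$, which is small for large $K$.
\end{proof}

\subsection{Growing a Large Cluster}

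Given $z$ and $Z^*$, join each close pair of good cells by a bond independently, with probability $1-e^{-\beta_L/2}$ where $L$ is its scale. Regard times in the same excursion of $Z$ as connected.

Split the integral in \eqref{eq:avoid} into the sets $\mathcal C_{uv}$ and the remainder. By \eqref{eq:pair} and Lemma~\ref{lem:coupling}, the exponent of our ferromagnet is $\sum\beta_L\one\{\sigma_u=\sigma_v\}$ plus terms with non-negative coefficients. Theorem~\ref{thm:griffiths} lets us discard those terms. So for all times $w,w'$,
\begin{equation}\label{eq:perc}
 \hE[\sigma_w\sigma_{w'}\mid z,Z^*]\ge\Pr[w\text{ is connected to }w'\mid z,Z^*].
\end{equation}

\begin{lemma}\label{lem:cluster}
There is a random set of mutually connected good cells whose total length $\omega\ell$ satisfies $\hE[1-\omega]\le CK^{-c}$.
\end{lemma}

\begin{proof}
We define a set $\mathcal G(J')$ of mutually connected good cells in each dyadic $J'$ of length at least $L_0$, and write $\omega(J')$ for the fraction of $J'$ that it covers. In a base interval take all good cells; by (i) they lie in one excursion. In a longer interval, take the union of the sets in its two halves if some bond joins them, and otherwise take the larger one. The set $\mathcal G(J')$ depends only on bonds inside $J'$.

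Fix $J'$ of length $L\ge2L_0$, and let $n=L/2\delta$ be the number of cells in each half. Let $q$ be the fraction of the $n^2$ pairs across the midpoint that are not close. Put $\theta=\min(\frac18,\frac1{48\kappa})$. By Proposition~\ref{prop:dom}, a given pair violates the second closeness condition with probability at most $6e^{-\lambda^2/6\kappa}\le6b^{-\theta}$. The fraction of pairs violating the first is at most $(2\lambda^2/L)^2\le C/b$, since $L>K\sqrt\ell$ implies $b<L$. Hence
\[
 \hE q\le Cb^{-\theta}.
\]
Our choice of parameters also gives
\[
 n^2\beta_L\ge c\,\delta^{-2}a^2L^{-1/2}b^{-1/8}\ge c\,b^{3/8}.
\]

Let $f=b^{-\theta/4}$. If one half has $\omega\le f$, then $\omega(J')$ is at least the mean of the values on the two halves, minus $f$. Suppose instead that both halves have $\omega>f$ and that $q\le f^2/2$. Then at least $f^2n^2/2$ close pairs join the two sets, and their bonds are independent of those already used. All of them are absent with probability at most $\exp(-f^2n^2\beta_L/4)$. Therefore
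\[
 \hE\Big[\tfrac12\big(\omega(J'^-)+\omega(J'^+)\big)-\omega(J')\Big]
 \le f+\frac{2\hE q}{f^2}+e^{-cf^2b^{3/8}}\le Cb^{-\theta/4}.
\]
Sum over the scales, for which $b=K,2K,4K,\dots$, and use \eqref{eq:good} for the base intervals. This gives $\hE[1-\omega(J)]\le CK^{-\theta/4}$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:typical}]
Let $\mu_o$ be the law of $X_V^1-X_o^1$ given $X$. Almost surely
\[
 \Big(\frac1\ell\int_J\sigma_w\,dw\Big)^2=1-4\,\mu_o(-\infty,z)\,\mu_o(z,\infty).
\]
By \eqref{eq:perc} and Lemma~\ref{lem:cluster}, the left side has expectation at least $\hE[\omega^2]\ge1-CK^{-c}$. Since $0<z\le2R$, it follows that for every $o\in J$,
\[
 \hE\big[\mu_o(-\infty,0]\;\mu_o(2R,\infty)\big]\le\chi,\qquad\chi=CK^{-c}.
\]
Now take $o=U$. Given $X$, the number $\mu_U(-\infty,0]$ is the distribution function of $X^1_V$ evaluated at an independent copy. So it is at most $\sqrt\chi$ with probability at most $\sqrt\chi$. Hence
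\[
 \hP[X_V^1-X_U^1>2R]=\hE\,\mu_U(2R,\infty)\le2\sqrt\chi .
\]
The same bound holds for the other coordinates and the opposite sign. Rescaling $K$ by a constant finishes the proof.
\end{proof}

\begin{proof}[Proof of the upper bound in Theorem~\ref{thm:three}]
Let $\ell=t-s$, and let $U_j$ be independent uniform points of $J_j=[s,s+2^{-j}\ell]$. The pair $(U_j,U_{j+1})$ has density at most $2$ with respect to the uniform law on $J_j^2$. Proposition~\ref{prop:typical}, with $K2^{j/8}$ in place of $K$, gives
\[
 \hP\big[|X_{U_j}-X_{U_{j+1}}|\ge K2^{-j/8}\ell^{1/4}\big]\le CK^{-c}2^{-cj/8}.
\]
Summing over $j$, we have $|X_{U_0}-X_s|\le CK\ell^{1/4}$ outside an event of probability $CK^{-c}$. The same argument applies to $|X_{U_0}-X_t|$.
\end{proof}

\section{Matching Lower Bounds}\label{sec:lower}

Let $r_T=T^{1/4}$ for $d\in\{1,3\}$, let $r_T=\sqrt{T/\log T}$ for $d=4$, and let $r_T=\sqrt T$ for $d\ge5$. We show that tilting the path by less than $r_T$ is cheap. Put $h_u=(u/T)e_1$ and
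\[
 D_r(X)=F(X+rh)+F(X-rh)-2F(X).
\]

\begin{lemma}\label{lem:tilt}
If $d\neq2$ and $0\le r\le\sqrt T$, then $\hE D_r\le Cr^2/r_T^2$.
\end{lemma}

\begin{proof}
Write
\[
 \mathcal E^r_{s,u}=\exp\Big(-\frac rT(Y_u^1-Y_s^1)-\frac{r^2}{2T^2}(u-s)\Big),\qquad
 \mathcal D_{s,u}=\mathcal E^r_{s,u}+\mathcal E^{-r}_{s,u}-2 .
\]
For $d=1$, the Cameron--Martin formula shows that the second difference of $M$ equals $\bE^Y[\mathcal D_{0,T}\max(X+Y)]$. Here $\mathcal D_{0,T}$ is centered with variance $4\cosh(r^2/T)-4\le Cr^4/T^2$. The maximum has variance at most $T$ by the Gaussian Poincar\'e inequality. So Cauchy--Schwarz and \eqref{eq:range} give $D_r\le Cr^2/\sqrt T$.

Let $d\ge3$. Divide $[0,T]$ into $\lceil T\rceil$ equal intervals $I_k=[t_k,t_{k+1}]$. Let $H_k$ be the set of traps that hit $X$ during $I_k$. Let $\tau_k$ be the first hitting time in $\bigcup_{j>k}I_j$, or $\infty$ if there is none. Decomposing by the last interval with a hit,
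\[
 F(X)=\sum_k\Lambda(H_k,\ \tau_k=\infty).
\]
The $k$-th event depends only on times after $t_k$, and $Y_{t_k}$ is distributed according to Lebesgue measure. So replacing $X$ by $X+rh$ amounts to weighting this term by $\mathcal E^r_{t_k,T}$. By optional stopping,
\begin{equation}\label{eq:stop}
 D_r(X)=\sum_k\int_{H_k}\mathcal D_{t_k,t_{k+1}}\,d\Lambda-\sum_k\int_{H_k\cap\{\tau_k\le T\}}\mathcal D_{t_k,\tau_k}\,d\Lambda .
\end{equation}

Put $\rho_k=1+\osc_{I_k}X+\osc_{I_k}Y$. On $H_k$ we have $|Y-X|\le\rho_k$ at both ends of $I_k$. By \eqref{eq:osc}, the variable $\rho_k$ has bounded moments once we average over $X$ and the increments of $Y$.

With $G=Y^1_{t_{k+1}}-Y^1_{t_k}$ we have $\mathcal D_{t_k,t_{k+1}}\le(r/T)^2G^2\cosh G$. Integrating first over $Y_{t_k}$, the first sum in \eqref{eq:stop} has expectation at most $Cr^2/T$.

For the second sum we use $-\mathcal D_{s,u}\le r^2(u-s)/T^2$. Given the increments of $Y$ in $I_k$ and $I_j$ with $j\ge k+2$, the increment between them has density at most $C(j-k)^{-d/2}$. Hence $\hE\Lambda(H_k\cap H_j)\le C(j-k)^{-d/2}$, and this also holds for $j=k+1$ since $\hE\Lambda(H_k)\le C$. The second sum therefore contributes at most
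\[
 \frac{Cr^2}{T^2}\sum_k\sum_{j>k}(j-k)^{1-d/2}\le\frac{Cr^2}T\sum_{i\le T}i^{1-d/2}\le\frac{Cr^2}{r_T^2}.\qedhere
\]
\end{proof}

\begin{proposition}\label{prop:anti}
If $d\ne2$, then $\hP[|X_T^1|\le\eps r_T]\le C\sqrt\eps$ for all $\eps>0$.
\end{proposition}

\begin{proof}
We may assume $\eps$ is small. Let $\hP^r$ be the law of $X+rh$. By the Cameron--Martin formula, the relative entropies satisfy
\[
 H(\hP\mid\hP^r)+H(\hP\mid\hP^{-r})=\frac{r^2}{\kappa T}+\nu\,\hE D_r .
\]
Lemma~\ref{lem:tilt} and Pinsker's inequality give $\|\hP-\hP^r\|_{\rm TV}\le Cr/r_T$ for $r\le\sqrt T$.

Let $n=\lceil\eps^{-1/2}\rceil$. The events $B_i=\{|X_T^1-3i\eps r_T|\le\eps r_T\}$ for $0\le i<n$ are disjoint. Taking $r=3i\eps r_T$ shows $\hP(B_i)\ge\hP(B_0)-Cn\eps$. Thus $\hP(B_0)\le1/n+Cn\eps$.
\end{proof}

\begin{proof}[Completion of the proofs of Theorems~\ref{thm:one}, \ref{thm:three} and \ref{thm:high}]
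Proposition~\ref{prop:anti} gives all the lower bounds on $X_T$. The upper bound in Theorem~\ref{thm:high} is \eqref{eq:osc}.

Only the lower bound on the maximum for $d=1$ remains. It is due to \cite{ADS17,Oz19}, and we recall the short argument. By \eqref{eq:range}, $F(0)\le F(X)\le F(0)+2\max|X|$. The Brownian small ball estimate then gives
\[
 \hP\big[\max|X|\le\eps T^{1/3}\big]\le e^{2\nu T^{1/3}}\,\frac{\bP[\max|X|\le\eps T^{1/3}]}{\bP[\max|X|\le T^{1/3}]}\le Ce^{(C-c\eps^{-2})T^{1/3}},
\]
which is at most $1/2$ for small $\eps$.
\end{proof}

\end{document}
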